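\documentclass[12pt]{article}

\usepackage{amssymb,amsthm,amsmath,mathrsfs,times}
\usepackage{sectsty,hyperref}
\partfont{\normalsize}
\sectionfont{\normalsize}
\subsectionfont{\mdseries\itshape\normalsize}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\rmD}{\mathrm{D}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmh}{\mathrm{h}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\DTC}{\mathrm{DTC}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\law}{\mathrm{law}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\X}{\mathscr{X}}
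\newcommand{\Y}{\mathscr{Y}}
\newcommand{\Od}{\mathscr{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{\Large A VARIATIONAL PROOF OF THE WEAK PINSKER THEOREM}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Austin proved that every ergodic automorphism is the direct product of a Bernoulli shift and a system of arbitrarily small entropy. We give a short proof of his theorem in its full form: relative to an arbitrary factor, with no restriction on entropy, and for free ergodic actions of countably infinite amenable groups.

The proof rests on one minimization. Given a measure $\mu$ on a finite product space, minimize dual total correlation plus half of the divergence from $\mu$. The optimality condition says exactly that the minimizer satisfies approximate tensorization of entropy, so the minimizer is concentrated. Conditioning $\mu$ on a superlevel set of the minimizer's density gives another concentrated measure. Partitions into such sets lead directly to Thouvenot's relative very weak Bernoulli condition.
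\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{The weak Pinsker property}

Let $T$ be an automorphism of a standard probability space $(X,\B_X,\mu)$. A \textbf{factor} is a $T$-invariant $\sigma$-subalgebra of $\B_X$, taken modulo null sets. The system is \textbf{relatively Bernoulli} over a factor $\G$ if there is a measurable map $\zeta$ from $X$ to a standard Borel space whose translates $\zeta\circ T^t$ are i.i.d., are jointly independent of $\G$, and generate $\B_X$ together with $\G$. The system is then the direct product of $\G$ and a Bernoulli shift. The same definitions apply to actions of countable groups.

Pinsker conjectured that every ergodic automorphism is the product of a K-automorphism and a system of entropy zero, and Ornstein disproved this~\cite{Orn73}. Thouvenot~\cite{Tho77} then introduced the \textbf{weak Pinsker property}, which asks for relative Bernoullicity over factors of arbitrarily small entropy. Whether it always holds was open for forty years, until Austin proved the following~\cite[Theorems A and 15.1]{Aus18}.

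\begin{thmA}[Austin]
Let $(X,\mu,T)$ be an ergodic automorphism, let $\Y$ be a factor, and let $\eps>0$. Then there is a factor $\G\supseteq\Y$, of relative entropy less than $\eps$ over $\Y$, over which $(X,\mu,T)$ is relatively Bernoulli. The same is true for every free and ergodic measure-preserving action of a countably infinite amenable group.
\end{thmA}

This paper gives a much shorter proof. Apart from textbook facts about entropy, it uses Thouvenot's relative isomorphism theorem, Krieger's generator theorem and Dye's theorem. The assertion about amenable groups also uses the Ornstein--Weiss extension of Dye's theorem and the existence of free factors of small entropy. These results are stated where they are needed. No result of~\cite{Aus18} is assumed.

\subsection*{Measure concentration}

As in~\cite{Aus18}, the difficulty lies in a statement about finite probability spaces. Let $K$ be a finite set. We write $\ol{d_n}$ for the transportation metric on $\Prob(K^n)$ defined by normalized Hamming distance, $\rmD$ for Kullback--Leibler divergence, and $\mu_{|U}$ for $\mu$ conditioned on $U$. The total correlation $\TC$ and the dual total correlation $\DTC$ are two measures of dependence among the coordinates, recalled in Section~\ref{sec:back}. Our main new step is this.

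\begin{thmB}
Let $\mu\in\Prob(K^n)$, and let $\nu$ minimize the function
\[\Phi(\lambda):=\DTC(\lambda)+\tfrac12\rmD(\lambda\,\|\,\mu)\]
on $\Prob(K^n)$. Then $\rmD(\nu\,\|\,\mu)\le 2\,\DTC(\mu)$, and
\begin{equation}\label{eq:T}
\ol{d_n}(\lambda,\nu)\le 2\sqrt{\rmD(\lambda\,\|\,\nu)/n}\qquad\text{for all }\lambda\in\Prob(K^n).
\end{equation}
\end{thmB}

Up to the constant,~\eqref{eq:T} is Marton's inequality for product measures~\cite{Mar86}. From Theorem B we deduce an explicit form of Austin's partition theorem~\cite[Theorem C]{Aus18}.

\begin{thmC}
Let $\mu\in\Prob(K^n)$, $0<r<1$, and $L\ge(\TC(\mu)+1)/r^2$. There is a partition $K^n=U_0\cup U_1\cup\dots\cup U_M$, with $M\le \rme^{11L}$ and $\mu(U_0)<r$, such that each $U=U_j$ with $j\ge1$ has positive measure and satisfies
\begin{equation}\label{eq:good}
\ol{d_n}(\lambda,\mu_{|U})\le 2\sqrt{\frac{\rmD(\lambda\,\|\,\mu_{|U})}{n}}+r+4\sqrt{\frac{\log (32L)}{n}}\qquad\text{for all }\lambda\in\Prob(K^n).
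\end{equation}
\end{thmC}

\subsection*{Relation to earlier work}

The overall strategy is Austin's. He discovered that $\DTC$ is the right quantity to decrease, and that it can be controlled by $\TC$ after deleting a few coordinates. Also his are the greedy construction of the partition, the use of two time-scales along a periodic tower, the iteration in Subsection~\ref{subs:limit}, and the reduction by orbit equivalence. His is the only previous proof of Theorem A that I know. His later paper~\cite{Aus20} has a short decomposition argument for the range $\DTC=o(n)$, but that range does not suffice for Theorem A.

The present proof departs from~\cite{Aus18} in three places.
\begin{enumerate}
\item Austin splits a non-concentrated measure in two using an exponential tilt, estimates the resulting decrement in $\DTC$, and iterates~\cite[Section 6]{Aus18}. We take a single minimizer. Its optimality condition (Lemma~\ref{lem:AT}) requires no estimates.
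\item Austin turns his mixture into a partition by sampling its terms, and then by a three-case argument involving equipartition and a random subset~\cite[Sections 7 and 8]{Aus18}. We take a superlevel set of one density (Proposition~\ref{prop:one-set}).
\item Austin reaches relative finite determination through a theory of extremal measures and kernels~\cite[Sections 9 and 11--14]{Aus18}. We verify the relative very weak Bernoulli condition, using a quantity that involves only one block (Section~\ref{sec:block}).
\end{enumerate}
The first two changes are the substantial ones. Part of the saving in the third comes from quoting Thouvenot's theorem in its very weak Bernoulli form, whereas Austin quotes the equivalent finitely determined form.

Approximate tensorization of entropy is a well-studied property~\cite{CMT15,Mar19}, and it is known to imply concentration: see, for example,~\cite[Fact 3.5]{CLV}. The direct proof of this implication in Lemma~\ref{lem:AT-T} is a discrete relative of the argument of Otto and Villani~\cite{OV00}. The device of optimizing the defect in a transportation inequality appears in~\cite{FGJ17}. The block-by-block coupling in Lemma~\ref{lem:concat} goes back to Ornstein~\cite{Orn74}.

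\subsection*{Outline of the paper}

Part I proves Theorems B and C, and contains no ergodic theory. Part II states Thouvenot's theorem and derives a criterion for its hypothesis. Part III combines the two to prove Theorem A.

\part{MEASURES ON HAMMING SPACES}

\section{Background on divergence, transportation and correlation}\label{sec:back}

Logarithms are natural, and $[n]:=\{1,\dots,n\}$. For $\lambda\in\Prob(K^n)$ and $S\subseteq[n]$, we write $\lambda_S$ for the marginal on $K^S$. The subscript $-i$ stands for $[n]\setminus\{i\}$. We use the basic properties of entropy and divergence from~\cite{CT06}. In particular, if $\lambda\ll\nu$, then the chain rule gives
\[\rmD_i(\lambda\,\|\,\nu):=\sum_x\lambda(x)\log\frac{\lambda(x_i\,|\,x_{-i})}{\nu(x_i\,|\,x_{-i})}=\rmD(\lambda\,\|\,\nu)-\rmD(\lambda_{-i}\,\|\,\nu_{-i}),\]
and this lies between $0$ and $\rmD(\lambda\,\|\,\nu)$.

The distance $\ol{d_n}(\lambda,\lambda')$ is the minimum, over all couplings of $\lambda$ and $\lambda'$, of the expected fraction of coordinates in which the two words differ. It is a continuous and jointly convex metric, bounded by $1$. A maximal coupling and Pinsker's inequality give
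\begin{equation}\label{eq:Pinsker}
\ol{d_n}(\lambda,\lambda')\le\sqrt{\rmD(\lambda\,\|\,\lambda')/2}.
\end{equation}
If $\lambda_{-i}=\lambda'_{-i}$, then the maximal coupling can be chosen to change only the $i^{\mathrm{th}}$ coordinate, so in that case
\begin{equation}\label{eq:Pinsker1}
\ol{d_n}(\lambda,\lambda')\le\frac1n\sqrt{\rmD(\lambda\,\|\,\lambda')/2}.
\end{equation}
Any coupling of $\lambda_S$ and $\lambda'_S$ extends to a coupling of $\lambda$ and $\lambda'$. Hence, if $|S|=m\ge1$, then
\begin{equation}\label{eq:lift}
\ol{d_n}(\lambda,\lambda')\le\frac mn\,\ol{d_m}(\lambda_S,\lambda'_S)+\frac{n-m}{n}.
\end{equation}

The \textbf{total correlation}~\cite{Wat60} and \textbf{dual total correlation}~\cite{Han75} of $\mu\in\Prob(K^n)$ are
\[\TC(\mu):=\sum_i\rmH_\mu(x_i)-\rmH(\mu)\qquad\text{and}\qquad\DTC(\mu):=\rmH(\mu)-\sum_i\rmH_\mu(x_i\,|\,x_{-i}).\]
Both are non-negative, by the chain rule. Since $\rmH(\mu)\le\sum_i\rmH_\mu(x_i)$, we have
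\begin{equation}\label{eq:DTC-TC}
\DTC(\mu)\le\sum_i\big[\rmH_\mu(x_i)-\rmH_\mu(x_i\,|\,x_{-i})\big]=\sum_i\big[\TC(\mu)-\TC(\mu_{-i})\big].
\end{equation}

Finally, $\TC(\mu)$ is the minimum of $\rmD(\mu\,\|\,\pi)$ over product measures $\pi$. For the minimizing $\pi$ and any set $W$,
\[\mu(W)\,\rmD(\mu_{|W}\,\|\,\pi)+\mu(W^{\mathrm c})\,\rmD(\mu_{|W^{\mathrm c}}\,\|\,\pi)=\TC(\mu)+\rmH_\mu(1_W).\]
Therefore
\begin{equation}\label{eq:TC-cond}
\mu(W)\,\TC(\mu_{|W})\le\TC(\mu)+\log2.
\end{equation}

\section{Proof of Theorem B}

The function $\Phi$ is continuous on the simplex $\{\lambda\ll\mu\}$ and infinite elsewhere, so it has a minimizer $\nu$. Since $\DTC(\nu)\ge0$,
\[\tfrac12\rmD(\nu\,\|\,\mu)\le\Phi(\nu)\le\Phi(\mu)=\DTC(\mu).\]
This is the first assertion of Theorem B. The second follows from the next two lemmas.

\begin{lem}[Approximate tensorization]\label{lem:AT}
Any minimizer $\nu$ of $\Phi$ satisfies
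\begin{equation}\label{eq:AT}
\rmD(\lambda\,\|\,\nu)\le2\sum_{i=1}^n\rmD_i(\lambda\,\|\,\nu)\qquad\text{for all }\lambda\ll\nu.
\end{equation}
\end{lem}

\begin{proof}
Let $\lambda\ll\nu$. By definition,
\[\Phi(\lambda)=\tfrac12\rmH(\lambda)-\sum_i\rmH_\lambda(x_i\,|\,x_{-i})-\tfrac12\int\log\mu\,\rmd\lambda.\]
Substitute the identities
\begin{align*}
\rmH(\lambda)&=-\int\log\nu\,\rmd\lambda-\rmD(\lambda\,\|\,\nu),\\
\rmH_\lambda(x_i\,|\,x_{-i})&=-\int\log\nu(x_i\,|\,x_{-i})\,\lambda(\rmd x)-\rmD_i(\lambda\,\|\,\nu).
\end{align*}
The result is
\begin{equation}\label{eq:expand}
\Phi(\lambda)=\int g\,\rmd\lambda+\sum_i\rmD_i(\lambda\,\|\,\nu)-\tfrac12\rmD(\lambda\,\|\,\nu),
\end{equation}
where $g$ is a real function on the support of $\nu$ that does not depend on $\lambda$.

For small $t$ of either sign, $\nu_t:=\nu+t(\lambda-\nu)$ is a probability measure with the same support as $\nu$, and $0\le \rmD_i(\nu_t\,\|\,\nu)\le\rmD(\nu_t\,\|\,\nu)=O(t^2)$. So~\eqref{eq:expand} gives
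\[\Phi(\nu_t)=\Phi(\nu)+t\int g\,\rmd(\lambda-\nu)+O(t^2).\]
By minimality the linear term vanishes, so $\int g\,\rmd\lambda=\int g\,\rmd\nu=\Phi(\nu)$. In view of~\eqref{eq:expand}, the inequality $\Phi(\lambda)\ge\Phi(\nu)$ is now exactly~\eqref{eq:AT}.
\end{proof}

\begin{lem}\label{lem:AT-T}
If $\nu\in\Prob(K^n)$ satisfies~\eqref{eq:AT}, then it satisfies~\eqref{eq:T}.
\end{lem}

\begin{proof}
Let $\lambda$ maximize the continuous function
\[\ol{d_n}(\lambda,\nu)-2\sqrt{\rmD(\lambda\,\|\,\nu)/n}\]
on the simplex $\{\lambda\ll\nu\}$. It suffices to show that $\lambda=\nu$, so suppose that $D:=\rmD(\lambda\,\|\,\nu)>0$. By~\eqref{eq:AT}, some $i$ has $\Delta:=\rmD_i(\lambda\,\|\,\nu)\ge D/(2n)$. Resample that coordinate according to $\nu$: that is, let
\[\lambda'(x):=\lambda_{-i}(x_{-i})\,\nu(x_i\,|\,x_{-i}).\]
Then $\rmD(\lambda'\,\|\,\nu)=D-\Delta$ and $\rmD(\lambda\,\|\,\lambda')=\Delta$. Using~\eqref{eq:Pinsker1} and then $\Delta\geq D/(2n)$, we find
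\[\ol{d_n}(\lambda,\nu)-\ol{d_n}(\lambda',\nu)\le\frac1n\sqrt{\frac\Delta2}\le\frac{\Delta}{\sqrt{nD}}<2\sqrt{\frac Dn}-2\sqrt{\frac{D-\Delta}{n}}.\]
So $\lambda'$ gives a strictly larger value than $\lambda$, a contradiction.
\end{proof}

\section{Proof of Theorem C}

It is enough to find one cell at a time.

\begin{prop}\label{prop:one-set}
Let $0<r<1$ and $L\ge1$, and let $\mu\in\Prob(K^n)$ have $\TC(\mu)\le rL$. Then some set $U$ with $\mu(U)\ge\rme^{-10L}$ satisfies~\eqref{eq:good}.
\end{prop}

\begin{proof}[Proof of Theorem C from Proposition~\ref{prop:one-set}]
Let $U_1,\dots,U_M$ be a maximal family of disjoint sets, each of which has measure at least $r\rme^{-10L}$ and satisfies~\eqref{eq:good}. Since $1/r\le L\le \rme^L$, we have $M\le\rme^{11L}$. Let $U_0$ be the complement of their union.

If $\mu(U_0)\ge r$, then $\TC(\mu_{|U_0})\le rL$ by~\eqref{eq:TC-cond}. Apply the proposition to $\mu_{|U_0}$ to obtain a set $U$. Then $U\cap U_0$ can be added to the family, contrary to maximality. So $\mu(U_0)<r$.
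\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one-set}]
\emph{Step 1: deleting coordinates.}\quad This step is a variational form of~\cite[Lemma 3.7]{Aus18}. Choose $S\subseteq[n]$ to minimize $\TC(\mu_S)-L|S|/n$, where the empty marginal has total correlation zero. Let $m:=|S|$. Comparing $S$ with $[n]$ gives $L(n-m)/n\le\TC(\mu)\le rL$, so
\[n-m\le rn.\]
Comparing $S$ with $S\setminus\{i\}$ gives $\TC(\mu_S)-\TC(\mu_{S\setminus\{i\}})\le L/n$ for each $i\in S$. Hence $\DTC(\mu_S)\le L$, by~\eqref{eq:DTC-TC}. Theorem B now provides $\nu\in\Prob(K^S)$ which satisfies $\rmD(\nu\,\|\,\mu_S)\le2L$ and also~\eqref{eq:T}, with $m$ in place of $n$.

\medskip

\emph{Step 2: a superlevel set.}\quad Let $\rho:=\rmd\nu/\rmd\mu_S$. Since $t\log t\ge-1$, we have $\int\log^+\rho\,\rmd\nu\le2L+1\le3L$. So Markov's inequality gives $\nu\{\rho\le\rme^{6L}\}\ge1/2$, and therefore
\[\int_0^{\rme^{6L}}\mu_S\{\rho\ge s\}\,\rmd s=\int\min\{\rho,\rme^{6L}\}\,\rmd\mu_S\ge\frac12.\]
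The interval $[0,1/4]$ contributes at most $1/4$ to the left-hand side, and the integral of $1/s$ over $[1/4,\rme^{6L}]$ is less than $8L$. It follows that some $s\in[1/4,\rme^{6L}]$ satisfies
\[s\cdot\mu_S\{\rho\ge s\}\ge\frac1{32L}.\]
Let $U:=\{x\in K^n:\rho(x_S)\ge s\}$, and let $\gamma$ be the marginal of $\mu_{|U}$ on $K^S$. Then
\[\mu(U)\ge\frac{\rme^{-6L}}{32L}\ge\rme^{-10L}\qquad\text{and}\qquad\gamma=\frac{1_{\{\rho\ge s\}}}{\mu(U)}\,\mu_S\le\frac{\rho}{s\,\mu(U)}\,\mu_S\le32L\,\nu.\]

\medskip

\emph{Step 3: transferring the inequality.}\quad Put $c:=\log(32L)$, and suppose that $D:=\rmD(\lambda\,\|\,\mu_{|U})$ is finite. Because $\gamma\le\rme^c\nu$, we have
\[\rmD(\gamma\,\|\,\nu)\le c\qquad\text{and}\qquad\rmD(\lambda_S\,\|\,\nu)\le\rmD(\lambda_S\,\|\,\gamma)+c\le D+c.\]
Apply~\eqref{eq:T} to $\lambda_S$ and to $\gamma$, and use the triangle inequality:
\[\ol{d_m}(\lambda_S,\gamma)\le2\sqrt{(D+c)/m}+2\sqrt{c/m}\le2\sqrt{D/m}+4\sqrt{c/m}.\]
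Since $m\leq n$ and $n-m\le rn$, inserting this into~\eqref{eq:lift} gives~\eqref{eq:good}.
\end{proof}

\begin{rmk}
To recover~\cite[Theorem C]{Aus18}, take $L=(\TC(\mu)+1)/r^2$ and note that $2\sqrt{D/n}\le D/(rn)+r$. Since $\TC(\mu)\le n\log|K|$, the last term of~\eqref{eq:good} is at most $r$ for large $n$. So the cells satisfy the inequality that Austin calls T$(rn,3r)$.
\end{rmk}

\part{RELATIVE BERNOULLICITY}

\section{Background on relative entropy and Thouvenot's theorem}

Fix an ergodic automorphism $(X,\mu,T)$. An \textbf{observable} is a measurable map $\xi$ from $X$ to a finite set $A$. We write $\xi_t:=\xi\circ T^t$ and $\xi_I:=(\xi_t)_{t\in I}$, and $[a;b)$ denotes an interval of integers. Let $\gen\xi$ be the factor generated by $\xi$, and let $\xi^-$ be the $\sigma$-algebra generated by $\xi_{(-\infty;0)}$.

For $\sigma$-algebras $\mathscr C\subseteq\mathscr D$ and any observable $\psi$, the conditional laws of $\psi$ satisfy
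\begin{equation}\label{eq:HD}
\int\rmD\big(\law(\psi\,|\,\mathscr D)\,\big\|\,\law(\psi\,|\,\mathscr C)\big)\,\rmd\mu=\rmH(\psi\,|\,\mathscr C)-\rmH(\psi\,|\,\mathscr D).
\end{equation}

The entropy of $\xi$ relative to a factor $\F$ is $\rmh(\xi\,|\,\F)=\rmH(\xi\,|\,\xi^-\vee\F)$. We use its standard properties~\cite{Gla03}. For another observable $\phi$, the chain rule gives
\begin{equation}\label{eq:drop}
\rmh(\xi\,|\,\F)-\rmh(\xi\,|\,\F\vee\gen\phi)\le\rmh(\phi\,|\,\F)\le\rmH(\phi\,|\,\F).
\end{equation}
If $\G=\F\vee\bigvee_{i\ge1}\gen{\phi^i}$ for a sequence of observables $\phi^i$, then iteration and martingale convergence give
\begin{equation}\label{eq:drop2}
\rmh(\xi\,|\,\F)-\rmh(\xi\,|\,\G)\le\sum_i\rmH(\phi^i).
\end{equation}
The same sum bounds the relative entropy of $\G$ over $\F$.

For a fixed observable $\xi$, we abbreviate
\[\lambda^\F_m:=\law(\xi_{[0;m)}\,|\,\xi^-\vee\F).\]
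This is a measurable function from $X$ to $\Prob(A^m)$. We say that $\xi$ is \textbf{relatively very weak Bernoulli} over $\F$ if
\begin{equation}\label{eq:VWB}
\int\ol{d_m}\big(\lambda^\F_m,\ \law(\xi_{[0;m)}\,|\,\F)\big)\,\rmd\mu\longrightarrow0\qquad\text{as }m\to\infty.
\end{equation}

\begin{thm}[Thouvenot~\cite{Tho75,Tho75b}; see also Kieffer~\cite{Kie84}]\label{thm:Tho}
Let $(X,\mu,T)$ be ergodic, let $\F$ be a factor of finite entropy, and let $\xi$ be an observable that is relatively very weak Bernoulli over $\F$. Then there is an observable $\zeta$ such that the $\zeta_t$ are i.i.d., $\gen\zeta$ is independent of $\F$, and $\F\vee\gen\zeta=\F\vee\gen\xi$.
\end{thm}

The sources assume that $\F$ is generated by an observable. By Krieger's theorem~\cite{Kri70}, every finite-entropy factor of an ergodic automorphism has this form. Recent statements of Theorem~\ref{thm:Tho} can be found in~\cite[Section 1]{AGTW} and~\cite[Section 2.4]{Ben}.

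\section{A criterion involving one block}\label{sec:block}

From here until the end of Subsection~\ref{subs:limit}, we assume:
\begin{quote}
\textbf{(O)}\quad $(X,\mu,T)$ has a factor $\Od$ isomorphic to the dyadic odometer.
\end{quote}
The letters $N$ and $\ell$ denote powers of $2$, and $\F$ and $\G$ denote factors that contain $\Od$. By (O), there are sets $B_N\in\Od$ such that the levels $T^tB_N$, $0\le t<N$, partition $X$, and such that
\begin{equation}\label{eq:nest}
B_\ell=\bigcup_{0\le j<N/\ell}T^{j\ell}B_N\qquad\text{for }\ell\le N.
\end{equation}
Let $P_N:=\mu_{|B_N}$, and let $\rmH_N$ denote entropy computed under $P_N$. On $B_N$, conditional laws given any $\sigma$-algebra containing $\Od$ are the same under $\mu$ and under $P_N$.

\begin{lem}\label{lem:block-ent}
For any observable $\xi$ and any $\F$, we have
\begin{enumerate}
\item[(a)] $\rmH_N(\xi_{[0;N)}\,|\,\xi^-\vee\F)=N\,\rmh(\xi\,|\,\F)$;
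\item[(b)] $N\,\rmh(\xi\,|\,\F)\le\rmH_N(\xi_{[0;N)}\,|\,\F)\le N\,\rmh(\xi\,|\,\F)+o(N)$ as $N\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Expand the left side of (a) by the chain rule. By invariance, the term for $\xi_t$ is the entropy of $\xi$ given $\xi^-\vee\F$, computed under $\mu_{|T^tB_N}$. The levels $T^tB_N$ lie in $\F$ and have measure $1/N$, so these terms add up to $N\,\rmH(\xi\,|\,\xi^-\vee\F)$. This proves (a), and hence the first inequality in (b).

In the same expansion of $\rmH_N(\xi_{[0;N)}\,|\,\F)$, the past $\xi^-$ is replaced by $\xi_{[-t;0)}$. Fix $k$. Bound the terms with $t<k$ by $\log|A|$, and in the others condition only on $\xi_{[-k;0)}$ and $\F$. This gives
\[\rmH_N(\xi_{[0;N)}\,|\,\F)\le k\log|A|+N\,\rmH(\xi\,|\,\xi_{[-k;0)}\vee\F).\]
Divide by $N$, let $N\to\infty$, and then let $k\to\infty$.
\end{proof}

\begin{dfn}
The \textbf{$N$-block error} of $\xi$ over $\F$ is
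\[\beta_N(\xi\,|\,\F):=\inf_\nu\int\ol{d_N}\big(\lambda^\F_N(x),\nu(x)\big)\,P_N(\rmd x),\]
where the infimum runs over $\F$-measurable functions $\nu:X\to\Prob(A^N)$.
\end{dfn}

Because $\nu$ is free to be chosen, this quantity is stable when the factor is enlarged.

\begin{lem}\label{lem:stable}
If $\F\subseteq\G$, then
\[\beta_N(\xi\,|\,\G)\le\beta_N(\xi\,|\,\F)+\sqrt{N\big(\rmh(\xi\,|\,\F)-\rmh(\xi\,|\,\G)\big)}.\]
\end{lem}

\begin{proof}
By~\eqref{eq:HD} and Lemma~\ref{lem:block-ent}(a), the quantity under the square root equals $\int\rmD(\lambda_N^\G\,\|\,\lambda_N^\F)\,\rmd P_N$. So by~\eqref{eq:Pinsker} and Jensen's inequality, the square root bounds $\int\ol{d_N}(\lambda_N^\G,\lambda_N^\F)\,\rmd P_N$. Any $\F$-measurable $\nu$ is also $\G$-measurable, so the triangle inequality finishes the proof.
\end{proof}

\begin{lem}\label{lem:concat}
If $\inf_N\beta_N(\xi\,|\,\F)=0$, then $\xi$ is relatively very weak Bernoulli over $\F$.
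\end{lem}

\begin{proof}
Fix $N$ and an $\F$-measurable $\nu$, and let $b:=\int\ol{d_N}(\lambda_N^\F,\nu)\,\rmd P_N$. For $m\ge N$, put
\[J(x):=\{t:\ 0\le t\le m-N,\ T^tx\in B_N\}.\]
The blocks $[t;t+N)$ for $t\in J(x)$ are disjoint and cover all but at most $2N$ points of $[0;m)$. Let $\theta(x)\in\Prob(A^m)$ be the product measure that has marginal $\nu(T^tx)$ on each such block and has a fixed letter in the remaining positions. Both $J$ and $\theta$ are $\F$-measurable.

Fix $x$, and draw a word with law $\lambda^\F_m(x)$ from left to right. On reaching the block at $t\in J(x)$, draw it together with a second block of law $\nu(T^tx)$. To do so, use an optimal coupling between $\nu(T^tx)$ and the conditional law of the current block given the letters of the first word drawn so far. Each of the second blocks is independent of the previous draws, so this produces a coupling of $\lambda_m^\F(x)$ with $\theta(x)$.

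The conditional law of $\xi_{[t;t+N)}$ given $\xi^-$, $\F$ and $\xi_{[0;t)}$ is $\lambda_N^\F\circ T^t$. Averaging the cost of our coupling over $x$ therefore gives
\[m\int\ol{d_m}(\lambda_m^\F,\theta)\,\rmd\mu\le2N+N\sum_{t=0}^{m-N}\int\big(1_{B_N}\cdot\ol{d_N}(\lambda_N^\F,\nu)\big)\circ T^t\,\rmd\mu\le2N+mb.\]
The conditional expectation of $\lambda_m^\F$ given $\F$ is $\law(\xi_{[0;m)}\,|\,\F)$, and $\theta$ is $\F$-measurable. By convexity of $\ol{d_m}$, the same bound thus holds with $\law(\xi_{[0;m)}\,|\,\F)$ in place of $\lambda_m^\F$. So the integral in~\eqref{eq:VWB} is at most $2b+4N/m$. By hypothesis, $N$ and $\nu$ can be chosen to make $b$ arbitrarily small.
\end{proof}

\part{THE WEAK PINSKER PROPERTY}

\section{Reducing the block error}

Theorem C enters the proof only through the next proposition.

\begin{prop}\label{prop:step}
Assume (O). Let $\xi$ be an observable, let $\F\supseteq\Od$ be a factor, and let $0<r<1$ and $\eta>0$. Then there are an observable $\phi$ and a power of two $N$ such that
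\[\rmH(\phi)<\eta\qquad\text{and}\qquad\beta_N(\xi\,|\,\F\vee\gen\phi)<4r.\]
\end{prop}

\begin{proof}
\emph{Step 1: two time-scales.}\quad Write $h:=\rmh(\xi\,|\,\F)$ and $a_N:=\rmH_N(\xi_{[0;N)}\,|\,\F)$, and let $\delta:=\eta r^3/24$. By Lemma~\ref{lem:block-ent}(b), we may fix $\ell$ with $a_\ell\le(h+\delta)\ell$. Let $N=n\ell$ be a large power of two. All limits below are taken as $N\to\infty$ with $\ell$ fixed.

Identify $A^N$ with $K^n$, where $K:=A^\ell$. Under this identification $\ol{d_N}\le\ol{d_n}$. Let $p_x\in\Prob(K^n)$ be the value at $x$ of $\law(\xi_{[0;N)}\,|\,\F)$. By invariance,~\eqref{eq:nest} and Lemma~\ref{lem:block-ent}(b),
\[\int\TC(p_x)\,P_N(\rmd x)=\sum_{j=0}^{n-1}\rmH_N(\xi_{[j\ell;(j+1)\ell)}\,|\,\F)-a_N=na_\ell-a_N\le\delta N.\]
So the $\F$-measurable set $W:=\{x\in B_N:\TC(p_x)\le\delta N/r\}$ has $P_N(W)\ge1-r$.

\medskip

\emph{Step 2: the new observable.}\quad Let $L:=2\delta N/r^3=\eta N/12$. Once $\delta N/r\ge1$, Theorem C applies to $p_x$ with these values of $r$ and $L$, for every $x\in W$. It gives a partition $(U_{x,j})_j$ of $K^n$ indexed by integers $0\le j\le\rme^{11L}$, where we allow empty cells. There are only finitely many such indexed partitions. Each satisfies the conclusion of Theorem C for a Borel set of measures, because~\eqref{eq:good} is a closed condition among measures with a given support. Choosing the first suitable partition from a fixed list therefore makes the choice $\F$-measurable.

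Define $\phi(x):=j$ if $x\in W$ and $\xi_{[0;N)}(x)\in U_{x,j}$, and $\phi(x):=0$ if $x\notin W$. Then $P_N\{\phi=0\}\le2r$. Since $\phi$ vanishes outside $B_N$,
\[\rmH(\phi)\le\rmH(1_{B_N})+\frac1N\log(1+\rme^{11L})=\frac{11}{12}\eta+o(1).\]

\medskip

\emph{Step 3: the past carries little further information.}\quad Let $\G:=\F\vee\gen\phi$, and let
\[\nu:=\law\big(\xi_{[0;N)}\,\big|\,\F\vee\sigma(\phi)\big).\]
This is $\G$-measurable. The observable $\phi$ is determined by $\xi_{[0;N)}$ and $\F$, so~\eqref{eq:HD} and Lemma~\ref{lem:block-ent}(a) give
\[\int\rmD(\lambda_N^\G\,\|\,\nu)\,\rmd P_N=\big(a_N-\rmH_N(\phi\,|\,\F)\big)-N\,\rmh(\xi\,|\,\G).\]
Since $\phi$ is constant outside $B_N\in\F$, we have $\rmH(\phi\,|\,\F)=\rmH_N(\phi\,|\,\F)/N$. Hence~\eqref{eq:drop} gives
\[N\,\rmh(\xi\,|\,\G)\ge Nh-\rmH_N(\phi\,|\,\F).\]
The entropy of $\phi$ cancels, and we are left with
\begin{equation}\label{eq:small}
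\int\rmD(\lambda_N^\G\,\|\,\nu)\,\rmd P_N\le a_N-Nh=o(N).
\end{equation}

\medskip

\emph{Step 4: concentration.}\quad At almost every $x$ with $\phi(x)=j\ge1$, the measure $\nu(x)$ equals $(p_x)_{|U_{x,j}}$. At these points we apply~\eqref{eq:good} with $\lambda=\lambda_N^\G(x)$, and on $\{\phi=0\}$ we bound the distance by $1$. Jensen's inequality and~\eqref{eq:small} then give
\[\beta_N(\xi\,|\,\G)\le\int\ol{d_n}(\lambda_N^\G,\nu)\,\rmd P_N\le2r+2\sqrt{\frac{a_N-Nh}{n}}+r+4\sqrt{\frac{\log(32L)}{n}}.\]
Since $n=N/\ell$, the right-hand side tends to $3r$. So both conclusions hold for all large $N$.
\end{proof}

\section{Completion of the proof of Theorem A}

\subsection{Extensions of the odometer}\label{subs:limit}

\begin{prop}\label{prop:odometer}
Assume (O), and let $\eps>0$. There are observables $\phi^1,\phi^2,\dots$ with $\sum_i\rmH(\phi^i)<\eps$ such that $(X,\mu,T)$ is relatively Bernoulli over $\G:=\Od\vee\bigvee_i\gen{\phi^i}$.
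\end{prop}

\begin{proof}
Choose observables $\xi^1,\xi^2,\dots$ that together generate $\B_X$. Let $\X_k:=\gen{\xi^1}\vee\dots\vee\gen{\xi^k}$, with $\X_0$ trivial. Let $(k_i)_{i\geq 1}$ be a sequence in which each positive integer occurs infinitely often.

Starting from $\G_0:=\Od$, we choose $\phi^i$ and $N_i$ recursively and set $\G_i:=\G_{i-1}\vee\gen{\phi^i}$. Proposition~\ref{prop:step}, applied to $\xi^{k_i}$ and $\G_{i-1}\vee\X_{k_i-1}$, lets us arrange that
\[\rmH(\phi^i)<2^{-i}\min\{\eps,1/N_1,\dots,1/N_{i-1}\}\quad\text{and}\quad\beta_{N_i}(\xi^{k_i}\,|\,\G_i\vee\X_{k_i-1})<2^{-i}.\]
Then $\sum_i\rmH(\phi^i)<\eps$ and $\sum_{j>i}\rmH(\phi^j)\le2^{-i}/N_i$. By~\eqref{eq:drop2} and Lemma~\ref{lem:stable},
\[\beta_{N_i}(\xi^k\,|\,\G\vee\X_{k-1})\le2^{-i}+2^{-i/2}\qquad\text{whenever }k_i=k.\]
So Lemma~\ref{lem:concat} shows that each $\xi^k$ is relatively very weak Bernoulli over $\G\vee\X_{k-1}$.

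This factor has finite entropy, because $\Od$ has entropy zero. Theorem~\ref{thm:Tho} therefore gives an observable $\zeta^k$ with i.i.d.\ translates such that $\gen{\zeta^k}$ is independent of $\G\vee\X_{k-1}$ and
\[\G\vee\X_{k-1}\vee\gen{\zeta^k}=\G\vee\X_k.\]
By induction, the factors $\G,\gen{\zeta^1},\gen{\zeta^2},\dots$ are independent, and together they generate $\B_X$. The map $\zeta:=(\zeta^1,\zeta^2,\dots)$ thus exhibits relative Bernoullicity over $\G$.
\end{proof}

\subsection{Arbitrary factors and amenable groups}

We remove assumption (O) by a change of orbits, following~\cite[Section 15]{Aus18}. Proposition~\ref{prop:odometer} bounds Shannon entropies, so no theorem about the behaviour of relative entropy under orbit equivalence is needed. We use the following classical result.

\begin{thm}[Dye~\cite{Dye59} for $\bbZ$; Ornstein and Weiss~\cite{OW80} in general]\label{thm:Dye}
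A free and ergodic measure-preserving action of a countably infinite amenable group on a standard probability space has, almost everywhere, the same orbits as some automorphism isomorphic to the dyadic odometer.
\end{thm}

\begin{proof}[Proof of Theorem A]
An ergodic automorphism with an atom is a finite rotation, and in that case we take $\G=\B_X$. Any other ergodic automorphism is a free action of $\bbZ$. So let $(T^g)_{g\in\Gamma}$ be a free ergodic action of a countably infinite amenable group $\Gamma$, possibly $\bbZ$.

\medskip

\emph{Step 1: making the factor free.}\quad There is a factor $\Y'\supseteq\Y$, of relative entropy less than $\eps/2$ over $\Y$, on which the action is free. For $\Gamma=\bbZ$, choose sets $E_i$ with $0<\mu(E_i)\to0$ and $\sum_i\rmH(1_{E_i})<\eps/2$, and let $\Y':=\Y\vee\bigvee_i\gen{1_{E_i}}$. This factor is ergodic and infinite, hence free. For general $\Gamma$, join $\Y$ with a free factor of entropy less than $\eps/2$. Every free ergodic action of $\Gamma$ has such a factor: see~\cite[Theorem 5.4]{DP02} or~\cite{STD16}.

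\medskip

\emph{Step 2: changing the orbits.}\quad Realize $\Y'$ by a factor map $\pi$ onto a free action $(Y,S)$. Let $S_1$ be the odometer with the same orbits as $S$ given by Theorem~\ref{thm:Dye}. By freeness, the equation $S_1^ty=S^{c(t,y)}y$ defines a bijection $c(\,\cdot\,,y):\bbZ\to\Gamma$ for almost every $y$. Put $T_1x:=T^{c(1,\pi x)}x$. Then $T_1$ is an automorphism of $(X,\mu)$, it satisfies $\pi T_1=S_1\pi$, and
\[T_1^tx=T^{c(t,\pi x)}x\qquad\text{for all }t\in\bbZ.\]
So $T_1$ has the same orbits as $T$, is ergodic, and satisfies (O) with $\Od=\Y'$. Moreover, for any measurable map $f$ on $X$, the families $(f\circ T_1^t)_{t\in\bbZ}$ and $(f\circ T^g)_{g\in\Gamma}$ differ only by a $\Y'$-measurable re-indexing. In particular, when joined with $\Y'$ they generate the same $\sigma$-algebra.

\medskip

\emph{Step 3: returning to the original action.}\quad Apply Proposition~\ref{prop:odometer} to $T_1$ with $\eps/2$ in place of $\eps$, obtaining $\phi^i$, $\G$ and $\zeta$. By Step 2, $\G$ is generated by $\Y'$ and the $\Gamma$-translates of the $\phi^i$. Hence $\G$ is a factor of the $\Gamma$-action, and its relative entropy over $\Y'$ is at most $\sum_i\rmH(\phi^i)<\eps/2$. By the chain rule, its relative entropy over $\Y$ is less than $\eps$.

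Conditionally on $\G$, the family $(\zeta\circ T_1^t)_{t\in\bbZ}$ is i.i.d.\ with the law of $\zeta$, and the re-indexing is deterministic. So conditionally on $\G$, the family $(\zeta\circ T^g)_{g\in\Gamma}$ is also i.i.d.\ with the law of $\zeta$. Thus this family is i.i.d.\ and independent of $\G$. By Step 2 again, it generates $\B_X$ together with $\G$. The action is therefore relatively Bernoulli over $\G$.
\end{proof}

\end{document}
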